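# Maximal degenerations of hyperkähler manifolds collapse to their essential skeleton

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that along every polarized semistable maximal degeneration of compact hyperkähler manifolds with $b_2\ge5$, the rescaled Ricci-flat metrics converge in the Gromov–Hausdorff sense, and that the limit is homeomorphic to the essential skeleton. This was conjectured by Kontsevich and Soibelman. Both spaces are identified with the base of a holomorphic Lagrangian fibration.

## 1. Results

A *hyperkähler manifold* is a compact simply connected Kähler manifold whose $H^{2,0}$ is spanned by a symplectic form. Its complex dimension is $N=2n$. We assume throughout that $b_2\ge5$, as holds in all known examples.

Let $\mathcal X\to\mathbb D$ be the restriction to a disc of a projective family over a curve, with $X_t$ hyperkähler for $t\ne0$. Let $\mathcal L$ be a line bundle on $\mathcal X$ that is ample on these fibres. We assume the family is *semistable*: $\mathcal X$ is smooth and $\mathcal X_0$ is a reduced simple normal crossing divisor. This can be arranged after a finite base change.

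The *essential skeleton* $\mathrm{Sk}$ is the subcomplex of the dual complex of $\mathcal X_0$ spanned by the components along which a relative holomorphic volume form vanishes to least order. It is homeomorphic to the dual complex of any good minimal dlt model [NX]. The degeneration is *maximal* if $\dim \mathrm{Sk}=N$. Put $T=-\log|t|$, and let $g_t$ be the Ricci-flat Kähler metric in the class $c_1(\mathcal L)/T$.

Kontsevich–Soibelman [KS, Conjecture 1], Gross–Wilson [GW, Conjecture 6.2] and Todorov conjectured that for a maximal degeneration, $g_t$ collapses to a real Monge–Ampère manifold with singularities in codimension two. Kontsevich and Soibelman also predicted that the limit is homeomorphic to $\mathrm{Sk}$.

**Theorem A.** *For every maximal degeneration as above there is a Lagrangian fibration $f:X\to B$, on a hyperkähler manifold deformation equivalent to $X_t$, with the following properties.*

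1. *As $t\to0$, $(X_t,g_t)$ converges in the Gromov–Hausdorff sense to the completion $\widehat B$ of a special Kähler metric on the regular locus $B^\circ$ of $f$. The space $\widehat B$ is homeomorphic to $B$, and $\widehat B\setminus B^\circ$ has Hausdorff dimension at most $2n-2$. There is an integral affine structure on $B^\circ$ in which the metric is Hessian with constant determinant.*
2. *There is a homeomorphism $\Psi:\mathrm{Sk}\to B$.*

The map $\Psi$ is a limit in measure of the special Lagrangian fibrations of $X_t$ (Lemma 6.1).

The base $B$ is $\mathbb{CP}^n$ if it is smooth [Hw], if $n=2$ [HX], or if it has quotient singularities [ZL]. The preprint [OAI2] proves this in general; see also [Ki]. We use these results only for the following consequence.

**Corollary.** *The skeleton and the Gromov–Hausdorff limit are both homeomorphic to $\mathbb{CP}^n$.*

Part 1 of Theorem A follows from a result about arbitrary sequences. Fix a component $\mathfrak M$ of the moduli space of marked hyperkähler manifolds, with Beauville–Bogomolov lattice $(\Lambda,q)$. Fix a primitive isotropic $e\in\Lambda$, and put $V=(e^\perp/e)\otimes\mathbb R$.

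A hyperkähler metric has a period, the positive 3-plane $W\subset\Lambda_{\mathbb R}$ spanned by its Kähler classes. Let $e_W$ be the orthogonal projection of $e$ to $W$, and let $P(W)\subset V$ be the image of $W\cap e^\perp$. Call the metric *normalized* if $2e_W$ is one of its Kähler classes. This fixes its scale.

**Theorem B.** *There is a Gromov–Hausdorff continuous family of compact metric spaces $B_P$, indexed by the positive 2-planes $P\subset V$, with the following property. If normalized metrics $g_j$ have periods $W_j$ with $q(e_{W_j})\to0$ and $P(W_j)\to P$, then $g_j$ converges to $B_P$. Each $B_P$ is the completed special Kähler base of a Lagrangian fibration.*

### Previous results

*The metric limit.* Gross–Wilson [GW], Gross–Tosatti–Zhang [GTZ1, GTZ2] and Tosatti–Zhang [TZ] treated collapse on a **fixed** fibration. Székelyhidi [Sz] allowed singular bases. This proves the metric conjecture for the special families obtained by hyperkähler rotation from a fixed fibration [TZ, Corollary 1.3].

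In a general degeneration the rotated complex structure also moves. Odaka–Oshima [OO] pointed this out, solved the K3 case, and left higher dimensions as a conjecture. Ouyang–Tian [OT] completed the K3 compactification. Li [Li] and Blum–Liu [BL] proved the metric SYZ conjecture, which concerns a region of almost full measure.

Engel–Mauri [EM] and OpenAI [OAI1] proved the hyperkähler SYZ conjecture, which we use. Engel–Mauri also obtained global special Lagrangian fibrations on $X_t$ when $b_2\ge5$. For the metric limit they refer to [TZ].

*The skeleton.* Kollár–Laza–Saccà–Voisin [KLSV] showed that $\mathrm{Sk}$ is a simply connected pseudomanifold with the **rational homology** of $\mathbb{CP}^n$. Brown–Mazzon [BM] found its homeomorphism type for Hilbert schemes and generalized Kummer varieties built from degenerating surfaces.

*What is new.* We prove convergence for arbitrary maximal degenerations in every dimension, and we identify the skeleton with the limit. Theorem B also gives the limits conjectured by Odaka–Oshima along their $(b_2-4)$-dimensional boundary strata. We do not treat their zero-dimensional cusps, and we do not claim that $\Psi$ is piecewise affine.

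### Method

We start from the idea in H. Liu's proof of surjectivity of the K3 period map [HL]: degeneration is governed by integral classes of zero or negative square whose periods tend to zero. Here the short isotropic class gives a Lagrangian fibration. The relevant negative classes are finite in number, and moving away from their walls makes the fibrations converge (§3).

In §§4–5 we prove estimates that remain uniform near those walls, adapting methods of [To, GTZ1]. In §6 we construct a Hölder map $\Psi$ by an energy estimate in the spirit of Li–Tosatti [LT]. Injectivity uses two complex structures. Plurisubharmonic (psh) functions on $X_t$ become psh in the limit for the rotated structure, and such functions cannot jump along a Hölder parametrization.

## 2. Results used

We write $\Delta=\operatorname{tr}_\omega i\partial\bar\partial$. Constants $c,C>0$ do not depend on the sequence index $j$.

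**(F1) Periods** [Hu, Ve1, Mar, AV1, AV2]. The period map of $\mathfrak M$ is a surjective local biholomorphism. The stabilizer $\mathrm{Mon}$ of $\mathfrak M$ has finite index in $O(\Lambda)$.

There are a set $\Sigma\subset\Lambda$ (the MBM classes) and a constant $D$, with $-D\le q(\delta)<0$ on $\Sigma$, such that the following holds. For a period $\sigma$, cut the positive cone $\mathcal C_\sigma\subset H^{1,1}_\sigma$ by the walls $\delta^\perp$, $\delta\in\Sigma\cap\sigma^\perp$. Taking Kähler cones is a bijection from the points of $\mathfrak M$ with period $\sigma$ to the resulting chambers.

**(F2) Fibrations.** If $e$ is nef on $X$, a multiple of $e$ is the pullback of the hyperplane class under a Lagrangian fibration $f:X\to B\subset\mathbb P^m$. The base is normal of dimension $n$ and the fibres are connected [EM, Theorem 1.2].

The sections defining $f$ extend to the small deformations on which $e$ stays of type $(1,1)$, and they define Lagrangian fibrations there. A smooth fibre $F$ is a torus, and the kernel of $H^2(X,\mathbb R)\to H^2(F,\mathbb R)$ is $e^\perp$ [Mat].

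Let $\omega_0$ be the multiple of the Fubini–Study form with $[f^*\omega_0]=e$. Let $B^\circ$ be the set of smooth points of $B$ that are regular values. Normalize the holomorphic symplectic form by $q(\operatorname{Re}\sigma)=2$.

For a $(1,0)$-covector $\xi$ on $B^\circ$, define a real vertical vector field by $\iota_{Y_\xi}\sigma=f^*\xi$. The flows of these fields make the fibres torsors under $T^*B^\circ/\Gamma$. The lattice bundle $\Gamma$ is locally spanned by closed holomorphic forms $\gamma_1,\dots,\gamma_N$.

Let $E$ be the flat Kähler form on a fibre that represents the restriction of any class $b$ with $q(b,e)=1$. The special Kähler metric [Fr], with Kähler form $\omega_B$, is given by
$$|\operatorname{Re}\xi|^2_{g_B}=E(Y_\xi,IY_\xi).\tag{2.1}$$
Write $\widehat B(X)$ for the completion of $(B^\circ,g_B)$.

For small $\tau\in\mathbb C$, the form $\sigma+\tau f^*\omega_0$ defines a *degenerate twistor deformation* $X^\tau$, on which $f$ is still a Lagrangian fibration [Ve2]. The fields $Y_\xi$ and the form $E$ do not change, so neither does $g_B$. Some $X^\tau$ is projective: take a rational class $a$ near a Kähler class and $\tau=-q(a,\sigma)/q(a,e)$. Hence results about $(B,g_B)$ for projective $X$ apply to every $X$.

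**(F3) The completion.** The identity of $B^\circ$ extends to a homeomorphism $\widehat B(X)\to B$, and $\widehat B(X)\setminus B^\circ$ has Hausdorff dimension at most $2n-2$. This is [TZ, Theorem 1.2] for smooth $B$ and [Sz] in general. The collapsed limit metric studied there is $g_B$ [GTZ2].

**(F4) Ricci curvature.** Consider a closed $4n$-manifold with $\mathrm{Ric}\ge0$, bounded diameter and normalized volume $\mu$. The following standard estimates have uniform constants.

- Volume comparison: $\mu(B_r)\ge cr^{4n}$ for $r\le1$.
- Green's inequality: if $\Delta u\ge-h$ with $h\ge0$, then $\sup u\le\int u\,d\mu+C\|h\|_{L^{4n}(\mu)}$.
- Mean value inequality: if $\Delta u\ge-1$ on $B_r(x)$, then $u(x)\le C_r(1+\int_{B_r(x)}|u|\,d\mu)$.
- Segment inequality [CC]: for $h\ge0$, we have $\iint(\int_{\gamma_{xy}}h)\,d\mu(x)\,d\mu(y)\le C\int h\,d\mu$, where $\gamma_{xy}$ is a minimal geodesic.

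**(F5) Potentials** [DGG, §1.4]. Let $\Theta$ be a smooth closed $(1,1)$-form in a Kähler class, not necessarily semipositive. Let $\Theta+i\partial\bar\partial\varphi$ be Kähler, with normalized volume $\mu$ and $\sup\varphi=0$. Suppose $\int e^{-\gamma u}d\mu\le A$ for all $\Theta$-psh $u$ with $\sup u=0$. Then $\varphi\ge u-C(N,\gamma,A)$ for every $\Theta$-psh $u\le0$.

## 3. The short isotropic class

For a period $\sigma\perp e$, put
$$\mathcal H_\sigma=\{\kappa\in H^{1,1}_\sigma:\ q(\kappa,e)>0,\ q(\kappa)>D\,q(\kappa,e)^2\}.$$
The next lemma is a form of an argument in [OO, Claim 4.18] and [EM].

**Lemma 3.1.** *If $\kappa\in\mathcal H_\sigma$ is Kähler on $X$, then so is every class in $(\kappa+\mathbb Re)\cap\mathcal H_\sigma$. In particular $e$ is nef.*

*Proof.* Suppose a wall $\delta^\perp$ contains a point $\kappa'$ of this half-line. Cauchy–Schwarz in the negative definite space $\kappa'^\perp\cap H^{1,1}_\sigma$ gives
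$$q(\delta,e)^2\le D\,q(\kappa',e)^2/q(\kappa')<1 .$$
So the integer $q(\delta,e)$ vanishes. Then $q(\delta,\kappa)=0$, a contradiction. ∎

A *standard sequence* consists of:

- points $X_j\to X$ of $\mathfrak M$, with $e$ nef on each $X_j$ and on $X$, and normalized forms $\sigma_j\to\sigma$;
- bounded Kähler classes $\beta_j$ on $X_j$ with $q(\beta_j,e)=1$;
- positive numbers $s_j\to0$, and the Ricci-flat forms $\omega_j\in a_je+s_j\beta_j$, where $a_j=1-s_jq(\beta_j)/2$.

Then $q(\omega_j)=2s_j$, so the hyperkähler triple is $\omega_I=\omega_j$, $\omega_J+i\omega_K=\sqrt{s_j}\,\sigma_j$. Limits of the $\beta_j$ need not be Kähler on $X$.

**Proposition 3.2.** *After a change of markings, every sequence as in Theorem B has a standard subsequence. The period of its limit $X$ projects to $P$.*

*Proof.* Let $X_j$ be the complex structure for which $g_j$ has Kähler class $2e_{W_j}$. Then $e$ has type $(1,1)$. Put $s_j=2q(e_{W_j})$ and write $2e_{W_j}=e+s_jb_j$. One has $q(b_j)=0$ and $q(b_j,e)=1$.

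The transvections
$$x\mapsto x+q(x,e)v-q(x,v)e-\tfrac12q(v)q(x,e)e,\qquad v\in V,$$
fix $e$, act trivially on $V$, and act simply transitively on $\{b:q(b)=0,\ q(b,e)=1\}$. A lattice of them lies in $\mathrm{Mon}$. We may therefore assume that $b_j$ converges. Since $\sigma_j\perp e,b_j$ and $P(W_j)\to P$, we may also assume $\sigma_j\to\sigma$. By Lemma 3.1, $\beta_j=b_j+De$ is Kähler on $X_j$ for large $j$. Let $\beta\in\mathcal H_\sigma$ be its limit.

It remains to find $X$. Put $W_\infty=\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma,\beta\rangle$. Since $q$ is bounded on $\Sigma$, only finitely many $\delta\in\Sigma$ are orthogonal to some member of a given compact set of positive 3-planes. So $\Sigma_0=\Sigma\cap W_\infty^\perp$ is finite, and it contains every $\delta\in\Sigma$ orthogonal to a 3-plane sufficiently near $W_\infty$.

Pass to a subsequence on which the set $S=\Sigma_0\cap\sigma_j^\perp$ and the signs of $q(\delta,\beta_j)$, $\delta\in S$, are constant. Project one $\beta_j$ to $H^{1,1}_\sigma$ and perturb it. This gives $v\in H^{1,1}_\sigma$ with these signs on $S$ and with $q(\delta,v)\ne0$ on $\Sigma_0$. Its projection $v_j$ to $H^{1,1}_{\sigma_j}$ has the same pairings with $S$.

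Fix a small $\eta>0$. For large $j$, the segment from $\beta_j$ to $\beta_j+\eta v_j$ meets no wall, so $\beta_j+\eta v_j$ is Kähler on $X_j$. The limit $\beta+\eta v\in\mathcal H_\sigma$ lies on no wall. It is therefore Kähler on some $X\in\mathfrak M$ with period $\sigma$, and $e$ is nef on $X$ by Lemma 3.1.

By openness of the Kähler condition, $\beta_j+\eta v_j$ is also Kähler on the small deformation of $X$ with period $\sigma_j$. By (F1), that deformation is $X_j$. ∎

## 4. Uniform estimates

Fix a standard sequence. By (F2) we can work on one smooth manifold, on which the complex structures, the forms $\sigma_j$, and the maps $f_j:X_j\to\mathbb P^m$ converge smoothly. Choose Kähler forms $\kappa_j$ on $X_j$ converging smoothly to a Kähler form on $X$.

The normalized volume $\mu_j$ of $\omega_j$ is proportional to $(\sigma_j\wedge\bar\sigma_j)^n$. It converges smoothly to a positive volume form $\mu$. Put $\alpha_j=f_j^*\omega_0$ and $\nu=f_*\mu$.

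**Lemma 4.1.** *We have $\operatorname{diam}(X_j,\omega_j)\le C$ and $\alpha_j\le C\omega_j$.*

*Proof.* If $\rho$ is 1-Lipschitz for $\omega_j$, then
$$\int|d\rho|^2_{\kappa_j}d\mu_j\le C\int\omega_j\wedge\kappa_j^{N-1}\le C.$$
The Poincaré inequality for $\kappa_j$ bounds the variance of $\rho$. Take $\rho$ to be the distance from one of two points realizing the diameter $d$. The balls of radius $d/4$ about these points have measure at least $4^{-4n}$, so the variance is at least $cd^2$. Thus $d\le C$.

Choose smooth $(1,1)$-forms $\theta_j\le C\kappa_j$ representing $\beta_j$. Choose smooth $\psi_j$ with $\theta_j+i\partial\bar\partial\psi_j>0$ and $\sup\psi_j=0$. Write
$$\omega_j=a_j\alpha_j+s_j\theta_j+i\partial\bar\partial\varphi_j,\qquad\sup\varphi_j=0.$$
Since the $\kappa_j$ converge smoothly, the Hörmander–Tian integrability estimate is uniform: $\int e^{-\gamma u}d\mu_j\le A$ for all $C\kappa_j$-psh $u$ with $\sup u=0$. So (F5) gives
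$$s_j\psi_j-C\le\varphi_j\le0.\tag{4.1}$$

Put $H=\operatorname{tr}_{\omega_j}\alpha_j$ and $\chi=\varphi_j-s_j\psi_j\ge-C$. Then $\Delta\chi\le N-H/2$. The Chern–Lu inequality gives $\Delta\log H\ge-CH$ where $H>0$. For a large fixed $A'$,
$$\Delta(\log H-A'\chi)\ge H-A'N .$$
The maximum principle yields $H\le Ce^{A'\chi}\le Ce^{-A's_j\psi_j}$. As $s_j\to0$, the integrability estimate for $\psi_j$ bounds $H$ in $L^{4n}(\mu_j)$. Finally $\Delta\log(1+H)\ge-CH$, and Green's inequality gives $H\le C$. ∎

Let $\pi_j:X_j\to B$ be $f_j$ followed by a nearest-point map to $B$. Near a point of $B^\circ$, choose holomorphic functions $z=(z_1,\dots,z_n)$ on an open subset of $\mathbb P^m$ that restrict to coordinates on $B^\circ$.

For large $j$, the map $z\circ f_j$ is a proper submersion with connected fibres over a fixed ball $U$. The map $f_j$ is constant on these fibres. So $f_j(X_j)$ is locally a graph converging smoothly to $B^\circ$, and $\pi_j$ differs from $z\circ f_j$ by local diffeomorphisms of the base tending smoothly to the identity. In local calculations we write $f_j$ for $z\circ f_j$.

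**Proposition 4.2.**

1. *Over each compact subset of $B^\circ$, the fibres of $\pi_j$ have diameter $O(\sqrt{s_j})$, and $|\pi_j^*\xi|_{\omega_j}=(1+o(1))|\xi|_{g_B}$ uniformly for covectors $\xi$.*
2. *For small $U$ there are covering maps $T^*U\to f_j^{-1}(U)$ such that the lifted hyperkähler structures subconverge smoothly on compact sets. The limit is invariant under translation by real linear combinations of the $\gamma_a$. The generators $Y_a$ of these translations satisfy*
$$\iota_{Y_a}(\omega_J+i\omega_K)=\gamma_a,\qquad\omega_I(Y_a,Y_b)=E_{ab},$$
*where $E_{ab}$ is the constant matrix of $E$. The projection to $(U,g_B)$ is a Riemannian submersion.*

*Proof.* We often omit $j$, and we shrink $U$ finitely many times, independently of $j$.

*The model.* The period forms $\gamma_{j,a}$ of $\sigma_j$ converge to $\gamma_a$. Write points of $T^*U$ as $\sum\theta^a\gamma_{j,a}$ with $\theta^a$ real. The semi-flat form
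$$\omega_{sf}=\tfrac12\textstyle\sum E_{ab}\,d\theta^a\wedge d\theta^b$$
is closed, semipositive and of type $(1,1)$, and $\omega_{sf}^{n+1}=0$.

Flowing along $Y_\xi/\sqrt s$ from a holomorphic section defines a covering $T^*U\to f_j^{-1}(U)$ with deck group $\sqrt s\,\Gamma_j$. The form $\omega_{sf}$ descends, and it has the same class $sE$ on the fibres as $\omega$. The $\partial\bar\partial$-lemma for torus fibrations ([GTZ1, Proposition 3.1], and [HT] in the Kähler case) says that the section can be chosen so that
$$\omega=\omega_{sf}+i\partial\bar\partial\phi'$$
for a smooth function $\phi'$ on $f_j^{-1}(U)$.

Let $\omega_U$ be the Euclidean form on $U$, and put $\hat\omega=\omega_{sf}+\omega_U$. On $T^*U$ these metrics converge smoothly. They are invariant under translations in $\theta$, so their curvatures are uniformly bounded.

The lift of $\sqrt s\,\sigma_j$ contracts with the vertical vector $\xi$ to give $\xi$. This determines its top power, so $\omega^N$ and $\hat\omega^N$ are uniformly comparable.

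*A bounded potential.* Since $\iota_{Y_\xi/\sqrt s}\,\omega_J=\operatorname{Re}f_j^*\xi$, we have
$$|Y_\xi/\sqrt s|_\omega=|\operatorname{Re}f_j^*\xi|_\omega.\tag{4.2}$$
Lemma 4.1 therefore gives $0\le\omega|_F\le C\omega_{sf}|_F$ on each fibre. The flat fibres have bounded shape and size $\sqrt s$. Their Green functions give
$$\operatorname{osc}_F\phi'\le Cs.\tag{4.3}$$

The closed form $\Xi=\sum_{k=0}^n\omega^k\wedge\omega_{sf}^{n-k}$ is positive on fibres, with fibre integral $c_0s^n$. Put $\Phi=(f_j)_*(\phi'\Xi)/(c_0s^n)$. Then $|\phi'-\Phi|\le Cs$ and
$$i\partial\bar\partial\Phi=(f_j)_*(\omega^{n+1})/(c_0s^n)\ge0.$$
The mass of this form is at most $Cs^{-n}\int[\omega]^{n+1}e^{n-1}$. This is bounded because $e^{n+1}=0$.

Let $\tilde\Phi$ be the convolution of $\Phi$ with a fixed radial mollifier. It is psh and $\tilde\Phi\ge\Phi$. The difference $\tilde\Phi-\Phi$ is the convolution of the Euclidean Laplacian of $\Phi$ with a fixed compactly supported $L^1$ kernel, so it is bounded in $L^1$.

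Put $\phi=\phi'-\tilde\Phi$ and $S=\operatorname{tr}_\omega\hat\omega$. Using Lemma 4.1, we get
$$\phi\le C,\qquad\int_{f_j^{-1}(U)}|\phi|\,d\mu_j\le C,\qquad\Delta\phi\le C-S.$$
By Lemma 4.1 again, balls of a fixed radius centred over a smaller base ball stay in $f_j^{-1}(U)$. The mean value inequality for $-\phi$ gives $|\phi|\le C$ over that smaller ball.

*Convergence.* Chern–Lu gives $\Delta\log S\ge-CS$. For a cutoff function $\zeta$ on the base, Lemma 4.1 gives $\Delta\log\zeta\ge-C\zeta^{-2}$. So for large $A$,
$$\Delta\big(\log(\zeta^2S)-A\phi\big)\ge S-C\zeta^{-2}.$$
The maximum principle gives $\zeta^2S\le C$. Since the volume forms are comparable, $C^{-1}\hat\omega\le\omega\le C\hat\omega$ over a smaller ball.

The interior Calabi and Schauder estimates for Ricci-flat Kähler metrics now bound all derivatives on compact subsets of $T^*U$. The holomorphic symplectic forms are parallel of fixed norm, so a subsequence of the triples converges smoothly.

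The deck groups become dense in the real span of the $\gamma_a$, which gives the invariance. By (4.3), the limit of $\omega$ agrees with the limiting semi-flat form on fibres. Then (4.2) and (2.1) show that the projection is a Riemannian submersion onto $g_B$. This holds for every subsequential limit. The deck groups have uniformly bounded fundamental domains, so part 1 follows. ∎

**Corollary 4.3.** *The set $B^\circ$ has integral affine coordinates $y^a$ that are pluriharmonic, and in which $g_B$ is Hessian with constant determinant. On the limit $T^*U$ they are the imaginary parts of $J$-holomorphic coordinates.*

*Proof.* The fibres are $\omega_J$-Lagrangian, so the $JY_a$ are horizontal. The $Y_a$ commute and preserve $J$. Hence $Y_a,JY_a$ form a commuting frame, dual to $J$-holomorphic coordinates $\vartheta^a+iy^a$. The $y^a$ are functions on $U$.

Write $\gamma_a=dZ_a$. The quaternion relations give
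$$\frac{\partial\operatorname{Im}Z_b}{\partial y^a}=\omega_K(Y_b,JY_a)=E_{ab},\qquad\frac{\partial\operatorname{Re}Z_b}{\partial y^a}=\omega_J(Y_b,JY_a)=g(JY_a,JY_b).$$
The first identity makes the $y^a$ constant linear combinations of the $\operatorname{Im}Z_b$. So they are pluriharmonic and well defined up to $GL(N,\mathbb Z)\ltimes\mathbb R^N$. The second shows that $g_B$ is Hessian. Its determinant is $\det g(Y_a,Y_b)=\det E_{ab}$. ∎

**Lemma 4.4.** *There is a bounded $f^*\omega_0$-psh function $w$ on $X$ with $f^*\omega_0+i\partial\bar\partial w\ge f^*\omega_B$ over $B^\circ$.*

*Proof.* The $\varphi_j$ are bounded in $L^1$, and their $\kappa_j$-Laplacians are bounded below. Let $w$ be a subsequential $L^1$ limit. Since $s_j\psi_j\to0$ in $L^1$, (4.1) gives $-C\le w\le0$. The forms $\omega_j$ converge weakly to $f^*\omega_0+i\partial\bar\partial w$. By Proposition 4.2, $\omega_j\ge(1-o(1))f_j^*\omega_B$ locally over $B^\circ$. Pass to the limit. ∎

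## 5. The Gromov–Hausdorff limit

**Proposition 5.1.** *For a standard sequence, the maps $\pi_j:X_j\to B=\widehat B(X)$ are Gromov–Hausdorff approximations with error tending to zero.*

*Proof.* Write $d_j$ and $d_B$ for the distances. Choose homogeneous polynomials $P_i$ of equal degree whose common zero set is $B\setminus B^\circ$, scaled so that $\sum|P_i|^2_{FS}\le1$. Put
$$u=f_j^*\log\textstyle\sum|P_i|_{FS}^2,\qquad X_j^R=\{u\ge-R\}.$$
For fixed $R$ and large $j$, the set $X_j^R$ lies over a fixed compact subset of $B^\circ$.

Fix $R_0$ and let $x,y\in X_j^{R_0}$. Lift almost minimizing paths in $B^\circ$ horizontally. Proposition 4.2 gives, uniformly,
$$d_j(x,y)\le d_B(\pi_jx,\pi_jy)+o(1).$$

For the converse, put $u_R=\max(u,-R)$. Lemma 4.1 gives $\Delta u_R\ge-C$. Multiplying by $u_R+R$ and integrating gives $\int|\nabla u_R|^2d\mu_j\le CR$.

For small $r$, Lemma 4.1 also gives $u\ge-R_0-1$ on the $r$-balls about $x$ and $y$. By the segment inequality, some minimal geodesic $\gamma$ between these balls satisfies $\int_\gamma|\nabla u_R|\le C_r\sqrt R$. Choose $R>R_0+1+C_r\sqrt R$. Then $\gamma$ stays in $X_j^R$, and Proposition 4.2 gives
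$$d_B(\pi_jx,\pi_jy)\le(1+o(1))\,(d_j(x,y)+4r).$$
As $r$ is arbitrary, the distortion of $\pi_j$ on $X_j^{R_0}$ tends to zero.

The quantity $\limsup_j\mu_j(X_j\setminus X_j^{R_0})$ tends to zero as $R_0\to\infty$. By volume comparison, for any $\delta>0$ the set $X_j^{R_0}$ is $\delta$-dense once $R_0$ and then $j$ are large. Moving a point by $\delta$ moves its $\pi_j$-image by at most $C\delta+o(1)$ in $\mathbb P^m$. By (F3) and compactness, this is also small for $d_B$. So the distortion tends to zero on all of $X_j$. Finally, $\pi_j$ converges uniformly to the surjection $f$, so its image becomes dense. ∎

**Proof of Theorem B.** By Propositions 3.2 and 5.1, it suffices to show that $\widehat B(X)$ depends only on the plane $P$ to which the period of $X$ projects, and does so continuously.

Let $\mathfrak M_e$ be the locus where $e$ is nef. By (F2), it is open in the locus where $e$ has type $(1,1)$. Suppose $X_j\to X$ in $\mathfrak M_e$, and choose convergent Kähler classes $\beta_j$ with $q(\beta_j,e)=1$. Apply Proposition 5.1 to each fixed $X_j$, and choose $s_j<1/j$ so that $\omega_j$ is $1/j$-close to $\widehat B(X_j)$. Applying it again to the resulting sequence gives $\widehat B(X_j)\to\widehat B(X)$. So $\widehat B$ is continuous on $\mathfrak M_e$.

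A very general period in $e^\perp$ has Picard group $\mathbb Ze$, so it has a single preimage in $\mathfrak M$. Two points of $\mathfrak M_e$ with the same period are therefore limits of the same sequence. Hence $\widehat B(X)$ depends only on the period.

By (F1) and Lemma 3.1, the periods that occur are exactly those $\sigma\perp e$ with $e\in\overline{\mathcal C_\sigma}$. They form a bundle over the positive 2-planes of $V$, with fibres $\sigma+\mathbb Ce$; the condition $e\in\overline{\mathcal C_\sigma}$ selects the orientation of the plane. Degenerate twistor deformations show that $\widehat B$ is locally constant on each fibre. It therefore descends to a continuous function $P\mapsto B_P$. ∎

**Proof of Theorem A(1).** Let $\lambda=c_1(\mathcal L)$. For a maximal degeneration, the logarithm of the monodromy on $H^2$ has the form
$$\mathfrak n(x)=q(x,e)v-q(x,v)e,$$
where $e$ is primitive isotropic, $v\in e^\perp$ and $q(v)>0$; see [KLSV] and [EM, §5]. Since $\mathfrak n\lambda=0$, we have $\lambda\perp e,v$.

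Write $t=\exp(2\pi i\tau)$ with $0\le\operatorname{Re}\tau<1$. By Schmid's nilpotent orbit theorem, the period of $X_t$ is $\Omega=\exp(\tau\mathfrak n)a(t)$, where $a$ is holomorphic at $0$ and $q(a(t),e)=1$. Hence
$$q(\operatorname{Re}\Omega,e)=1,\qquad\operatorname{Im}\Omega\in e^\perp,\qquad\operatorname{Im}\Omega\equiv\tfrac{T}{2\pi}v+O(1)\pmod e.$$
The period of $g_t$ is $W=\langle\operatorname{Re}\Omega,\operatorname{Im}\Omega,\lambda\rangle$. Since $q(\operatorname{Re}\Omega)=q(\operatorname{Im}\Omega)$, we get
$$e_W=\frac{\operatorname{Re}\Omega}{q(\operatorname{Re}\Omega)},\qquad q(e_W)\sim\frac{4\pi^2}{q(v)T^2},\qquad P(W)\to\langle\lambda,v\rangle .$$
The normalized metric is thus $(c+o(1))g_t$ for a constant $c>0$. Theorem B gives convergence as $t\to0$. The other assertions follow from (F3) and Corollary 4.3. ∎

## 6. The skeleton

By Proposition 3.2, choose $t_j\to0$ so that the normalized metrics form a standard sequence. Since $\lambda\perp e$, we can choose the phases of $\sigma_j$ so that **$J$ is the original complex structure of $X_{t_j}$**. Thus $[\omega_J]=(c+o(1))\lambda/T$. We pass to subsequences freely.

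### Charts

Let $p\in\mathcal X_0$ lie on exactly $k+1$ components. Choose coordinates $z_0,\dots,z_N$ centred at $p$, defined near the closed unit polydisc $U_p$, such that $z_0\cdots z_k=c_pt$ with $c_p\ge1$. We take $z_1,\dots,z_N$ to be rational functions on $\mathcal X$. They are coordinates on $U_p\cap X_t$.

The stratum through $p$ corresponds to a closed face
$$\tau_p=\{x\in\mathbb R^k_{\ge0}:\textstyle\sum x_a\le1\}$$
of the dual complex. Define $\mathrm{Log}:U_p\cap X_t\to\tau_p$ by $x_a=-T^{-1}\log|z_a|$.

A *coordinate curve* in $U_p\cap X_t$ is obtained by fixing all but one of $z_1,\dots,z_N$. It lies in a one-dimensional component of the intersection of $X_t$ with $N-1$ hypersurfaces of bounded degree. By Bézout's theorem, that component has bounded degree in a fixed projective embedding, hence bounded $\mathcal L$-degree. Therefore
$$\int_{\mathcal C}\omega_J\le C/T\quad\text{for every coordinate curve }\mathcal C.\tag{6.1}$$

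Call $p$ *essential* if $\tau_p$ is an $N$-dimensional face of $\mathrm{Sk}$. These faces cover $\mathrm{Sk}$, since it is a pseudomanifold [NX]. In an essential chart, a suitably normalized relative volume form is a unit times $\bigwedge d\log z_a$.

The resulting volume asymptotics [BJ] are as follows. Over compact subsets of the interior of an essential face, the density of $\mu_j$ with respect to $dx\,d(\arg z)$ converges uniformly to a positive constant. The limit measure $\mu_{\rm Sk}$, which is a positive multiple of Lebesgue measure on each essential face, has total mass one. So we may ignore the complement of the essential charts when discussing convergence in $\mu_j$-measure.

### Construction of $\Psi$

Embed $\mathbb P^m$ smoothly in a Euclidean space.

**Lemma 6.1.** *There is a continuous surjection $\Psi:\mathrm{Sk}\to B$ that is $\frac12$-Hölder on each face, satisfies $\Psi_*\mu_{\rm Sk}=\nu$, and has $f_j-\Psi\circ\mathrm{Log}\to0$ in measure along a subsequence.*

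*Proof.* Let $U_p'\subset U_p$ be the open polydisc of radius $\exp(-N-1)$. Cover $\mathcal X_0$ by finitely many $U'_p$. All essential points occur among the centres.

For $y\in U'_p\cap X_{t_j}$, put $\ell_a=-\log|z_a(y)|$ for $1\le a\le k$, and consider the box
$$Q(\ell)=\{\,|\log|z_a|+\ell_a|<1\ \ (1\le a\le k),\quad|z_a|<1\ \ (a>k)\,\}\subset U_p\cap X_{t_j}.$$
Give it the flat metric $\sum_{a\le k}|d\log z_a|^2+\sum_{a>k}|dz_a|^2$. All these boxes are isometric.

By Lemma 4.1, the $f_j$ are uniformly Lipschitz. By (6.1), their Dirichlet energy on each coordinate curve is at most $C/T$. This energy is conformally invariant, so the same bound holds in the flat metric.

Let $m_j(\ell)$ be the flat average of $f_j$ on $Q(\ell)$. Fubini's theorem and the Poincaré inequality give
$$\int_{Q(\ell)}|f_j-m_j(\ell)|^2\le C/T.\tag{6.2}$$
Jensen's inequality and Fubini's theorem give $\int|\partial_am_j|^2d\ell_a\le C/T$ along every coordinate segment. Two admissible values $\ell,\ell'$ can be joined through their coordinatewise minimum by at most $2k$ such segments. Hence
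$$|m_j(\ell)-m_j(\ell')|\le C\,(|\ell-\ell'|/T)^{1/2}.$$
By Arzelà–Ascoli, there is a $\frac12$-Hölder map $\Psi_p$ on the closed simplex $\tau_p$ such that $\sup_\ell|m_j(\ell)-\Psi_p(\ell/T)|\to0$ along a subsequence.

We check that these maps glue. Let $y\in U'_p\cap U'_{p'}$ lie in an open stratum $Z^\circ$, and let $x$ lie in the interior of the corresponding face. Choose $y_j\in X_{t_j}$ with $y_j\to y$ and $\mathrm{Log}\,y_j\to x$. The second condition holds in both charts, because local equations of a component differ by units.

Near $y$, the two flat metrics are uniformly equivalent, since both come from Hermitian metrics on the relative logarithmic tangent bundle. So the two boxes containing $y_j$ share a ball of fixed radius. Then (6.2) gives $\Psi_p(x)=\Psi_{p'}(x)$. Since $Z^\circ$ is connected, all charts meeting it define the same map on its face.

We obtain a continuous map $\Psi$ on the dual complex, which we restrict to $\mathrm{Sk}$. Averaging (6.2) over $\ell$ in the essential charts gives convergence in measure. Since $(f_j)_*\mu_j\to\nu$, it follows that $\Psi_*\mu_{\rm Sk}=\nu$. The measures $\mu_{\rm Sk}$ and $\nu$ have supports $\mathrm{Sk}$ and $B$, so $\Psi(\mathrm{Sk})=B$. ∎

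### Two lemmas on psh functions

**Lemma 6.2.** *Let $u_j\le0$ be $C\omega_J$-psh functions on $X_{t_j}$, bounded in $L^1(\mu_j)$. Along a subsequence, $u_j-u\circ\pi_j\to0$ in measure, where $u\le0$ is continuous on $B^\circ$ and $i\partial\bar\partial u\ge-C'\omega_B$.*

*Proof.* Lift $u_j$ to the covers of Proposition 4.2. A fixed ball in the fibre of $T^*U$ meets $O(s_j^{-n})$ fundamental domains and contains at least $cs_j^{-n}$ of them. So local $L^1$ norms upstairs are comparable to $L^1(\mu_j)$ norms downstairs.

The lifts have Laplacians bounded below, for smoothly converging metrics. They therefore subconverge in $L^1_{loc}$. The limit is invariant under all the translations, so it is a function $u$ on $U$. A diagonal argument defines $u$ on $B^\circ$. Since $\nu(B^\circ)=1$, we get convergence in measure.

The limit is $C\omega_J$-psh. In the coordinates $\vartheta^a+iy^a$ of Corollary 4.3, this says $(u_{ab})\ge-C((g_B)_{ab})$ in the sense of distributions. So $u$ is locally semiconvex, hence continuous. Since the $y^a$ are pluriharmonic on $B^\circ$,
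$$i\partial\bar\partial u=\sum u_{ab}\,i\partial y^a\wedge\bar\partial y^b\ge-C\sum(g_B)_{ab}\,i\partial y^a\wedge\bar\partial y^b=-C'\omega_B .$$
The constant does not depend on $U$. ∎

**Lemma 6.3.** *Let $v$ be psh near a compact set $F\subset X$, and equal to a finite constant $a$ on $F$. For all $\delta,A>0$,*
$$\mu\{\operatorname{dist}(\cdot,F)<r,\ |v-a|>\delta\}=O(r^A)\qquad(r\to0).$$

*Proof.* Work in finitely many coordinate charts. For $y\in F$, let $M_y(r)\ge a$ be the maximum of $v$ on the closed ball of radius $r$ about $y$. By upper semicontinuity and compactness, $\epsilon(r)=\sup_{y\in F}M_y(r)-a$ tends to zero. In particular $v\le a+\delta$ near $F$.

Since $M_y$ is convex in $\log r$,
$$M_y(5r)-M_y(r)<\eta_r:=C\,\frac{\epsilon(\sqrt r)+r}{|\log r|}.$$
Hörmander's estimate [Hö, Theorem 4.4.5] states that if $\psi<1$ is psh on the unit ball and $\psi(0)=0$, then $\int_{B_{1/2}}e^{-\psi}\le C$. Apply it to $(v-M_y(r))/\eta_r$ on the ball of radius $4r$ about a point where $M_y(r)$ is attained. This gives
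$$\mu\big(B_r(y)\cap\{v<a-\delta\}\big)\le Cr^{2N}\exp(-\delta/\eta_r).$$
The $cr$-neighbourhood of $F$ is covered by $O(r^{-2N})$ such balls. Since $\eta_r|\log r|\to0$, the lemma follows. ∎

### Injectivity

Let $p$ be essential, and put $x_0=1-\sum_{a\ge1}x_a$. For a nonzero holomorphic germ $h=\sum c_{\mathbf m}z^{\mathbf m}$ at $p$, define
$$\operatorname{trop}_ph\,(x)=\min\{\langle\mathbf m,x\rangle:c_{\mathbf m}\ne0\}.$$
This function is continuous and piecewise affine on $\tau_p$. Extend the definition to meromorphic germs by subtraction.

Off finitely many hyperplanes in the interior of $\tau_p$, a single monomial dominates. So there is an open set $G\subset\tau_p$ of full measure such that
$$T^{-1}\log|h|+\operatorname{trop}_ph\circ\mathrm{Log}\to0\quad\text{uniformly over compact subsets of }G.\tag{6.3}$$

**Lemma 6.4.** *Let $p,p'$ be essential, and let $x\in\tau_p$ and $x'\in\tau_{p'}$ satisfy $\Psi(x)=\Psi(x')$. Then $\operatorname{trop}_pR(x)=\operatorname{trop}_{p'}R(x')$ for every nonzero rational function $R$ on $\mathcal X$.*

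*Proof.* **Step 1: descent to the base.** Write $R=S_1/S_2$ with $S_1,S_2\in H^0(\mathcal X,\mathcal L^d)$. This is possible because $\mathcal L$ is ample on the general fibre. Give $\mathcal L^d|_{X_{t_j}}$ a Hermitian metric with curvature proportional to $\omega_J$, and put
$$u_{i,j}=T^{-1}\log|S_i|,\qquad i=1,2.$$
These functions are $C\omega_J$-psh. Scale the Hermitian metric so that the larger of their two suprema is zero.

By Green's inequality, the function with supremum zero is bounded in $L^1$. By (6.3), the difference of the two is bounded on a set of measure at least $c$. So the other supremum is bounded too, and both functions are bounded in $L^1$.

Lemma 6.2 gives limits $u_1,u_2$ on $B^\circ$. These are continuous and $\nu(B^\circ)=1$, so Lemma 6.1 gives $u_{i,j}-u_i\circ\Psi\circ\mathrm{Log}\to0$ in measure. By (6.3),
$$(u_2-u_1)\circ\Psi=\operatorname{trop}_pR\quad\text{almost everywhere on }\tau_p,\tag{6.4}$$
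and likewise on $\tau_{p'}$.

**Step 2: $u_i\circ\Psi\ge-C$ almost everywhere on $\tau_p$.** Trivialize $\mathcal L^d$ on $U_p$, so that $S_i$ becomes a function $h$. Then $u_{i,j}=T^{-1}\log|h|-\phi_j$, where $i\partial\bar\partial\phi_j$ is a bounded positive multiple of $\omega_J$.

The average $\bar\phi_j$ of $\phi_j$ over the torus fibres of $\mathrm{Log}$ is convex. By Step 1 and (6.3), it is bounded in $L^1_{loc}(G)$. As $G$ is dense, a subsequence converges locally uniformly on the open simplex to a convex function $\bar\phi$.

By (6.1), the derivative $\partial\bar\phi_j/\partial\ell_a$ varies by at most $C/T$ along each segment in the $a$-th coordinate direction. Since $x_a=\ell_a/T$, the slope of $\bar\phi$ along each coordinate segment varies by at most $C$. Thus a bound for $|\bar\phi|$ on a subsegment of fixed length gives a bound on the whole segment.

Start from the cube $[\frac1{4N},\frac1{2N}]^N$ and extend in one coordinate at a time. This bounds $\bar\phi$ on $(0,\frac1{2N}]^N$, and then on all coordinate segments meeting that set. These segments come arbitrarily close to every vertex. By convexity, $\bar\phi\le C$ on the open simplex.

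For any ball $O\Subset G$, Fatou's lemma applied to $-u_{i,j}\ge0$ now gives
$$\int_O(-u_i\circ\Psi)\,d\mu_{\rm Sk}\le\int_O(\operatorname{trop}_ph+\bar\phi)\,d\mu_{\rm Sk}\le C\mu_{\rm Sk}(O).$$
The constant is independent of $O$, which proves the claim.

**Step 3: the value at a point of $B$.** Put $b=\Psi(x)$ and $F=f^{-1}(b)$. Let $\rho$ be a smooth local potential of $\omega_0$ at $b$. By Lemmas 4.4 and 6.2, the functions
$$v_i=u_i\circ f+C'(w+\rho\circ f)$$
are psh and bounded above near $F$, off the analytic set $f^{-1}(B\setminus B^\circ)$. They therefore extend to psh functions near $F$.

The fibre $F$ is compact, connected and analytic, so $v_i$ equals a constant $a_i\in[-\infty,\infty)$ on it. By Step 2 and the continuity of $\Psi$, there are points of $B^\circ$ tending to $b$ at which $u_i\ge-C$. Upper semicontinuity gives $a_i>-\infty$.

By the Łojasiewicz inequality, the preimage under $f$ of the Euclidean $r$-ball about $b$ lies within distance $Cr^\epsilon$ of $F$, for some $\epsilon>0$. Apply Lemma 6.3 to $v_1$ and $v_2$. For all $\delta,A>0$ we obtain
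$$\nu\{y\in B^\circ:\ |y-b|<r,\ |(u_2-u_1)(y)-(a_2-a_1)|>\delta\}=O(r^A).\tag{6.5}$$

Suppose $\operatorname{trop}_pR(x)\ne a_2-a_1$. The ball of radius $cr^2$ about $x$ in $\tau_p$ has measure at least $c'r^{2N}$. By the Hölder estimate, $\Psi$ maps it into the $r$-ball about $b$. By (6.4) and the continuity of $\operatorname{trop}_pR$, almost all of it maps into the set in (6.5), for a fixed $\delta$ and all small $r$. Since $\Psi_*\mu_{\rm Sk}=\nu$, this contradicts (6.5) for $A>2N$.

Hence $\operatorname{trop}_pR(x)=a_2-a_1$. The same argument gives $\operatorname{trop}_{p'}R(x')=a_2-a_1$. ∎

**Proof of Theorem A(2).** Let $x\ne x'$ be points of $\mathrm{Sk}$. They lie in the interiors of the faces corresponding to closed strata $Z$ and $Z'$.

If $Z=Z'$, both points lie in one essential face $\tau_p$, and some $\operatorname{trop}_pz_a=x_a$ separates them.

Otherwise we may assume $Z'\not\subset Z$. Choose essential $p,p'$ with $x\in\tau_p$ and $x'\in\tau_{p'}$. By projectivity, there is a rational function $R$, regular at $p$ and $p'$, that vanishes on $Z$ but not identically on $Z'$. Then
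$$\operatorname{trop}_pR(x)>0=\operatorname{trop}_{p'}R(x').$$

In both cases Lemma 6.4 gives $\Psi(x)\ne\Psi(x')$. So $\Psi:\mathrm{Sk}\to B$ is a continuous bijection of compact Hausdorff spaces, and hence a homeomorphism. ∎
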